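\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Euler equations with quadratic kinetic energy]{Euler equations from Newtonian dynamics with quadratic kinetic energy and a vanishing conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For particles in dimension two or three with kinetic energy $|v|^2/2$ and a repulsive pair potential, perturbed by a conservative noise that disappears in the limit, we prove that the densities of mass, momentum and energy converge to the solution of the compressible Euler equations, as long as it is smooth and stays in a single phase. Earlier derivations at positive density had to modify the kinetic energy or to assume a bound on large velocities. We prove such a bound, uniformly in the parameters of the noise, by means of a variational energy estimate for the entropy production.
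\end{abstract}

\maketitle

\section{Introduction}

A basic aim of Statistical Mechanics is to obtain the equations of fluids from the motion of molecules. For deterministic dynamics at positive density, the ergodic properties that this requires are out of reach. The usual substitute is to add a noise that respects the conservation laws and leaves no trace in the limit. We refer to the books \cite{kl,sp} for the general picture.

This paper deals with the compressible Euler equations
\begin{equation}\label{euler}
\begin{cases}
\p_t\rho+\dv(\rho u)=0\,,\\
\p_t(\rho u)+\dv(\rho u\otimes u)+\nabla P=0\,,\\
\p_t e+\dv\big((e+P)u\big)=0\,,
\end{cases}
\end{equation}
where $P$ is the thermodynamic pressure of the interaction. Olla, Varadhan and Yau \cite{ovy} derived them from a Hamiltonian system with weak conservative noise, by the relative entropy method of \cite{y}. They had to replace the kinetic energy $|v|^2/2$ by a function with bounded gradient. The reason is that the true energy current is cubic in the velocities, whereas entropy controls only quadratic quantities. The derivation for the true kinetic energy has remained open since then.

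Our main theorem gives such a derivation, for a suitable vanishing noise. With about $N^d$ particles on the torus $\bb T^d$, $d\in\{2,3\}$, it states that
\begin{equation*}
\frac1{N^d}\sum_i\big(1,v_i(t),e_i(t)\big)\,\delta_{q_i(t)}\;\longrightarrow\;(\rho,\rho u,e)(t,x)\,dx
\end{equation*}
in probability, where $e_i$ is the energy of particle $i$. The Hamiltonian is not modified, and no hypothesis is made on the velocities at positive times.

The noise rotates at random the relative velocity of pairs of particles, so it conserves momentum and energy and is Galilean invariant. It has two parts. The first is of the kind used in \cite{ovy}: it has microscopic range and provides ergodicity. The second acts on all pairs at macroscopic distance less than $R$, in the spirit of the delocalized collisions of \cite{po}. Its rate is a small constant $\nu$ times a factor that grows with the relative speed and with the local crowding. We send $N\to\infty$ and then $R\to0$, and $\nu$ may vanish with $R$. In that case a typical particle receives from the second part a vanishing total amount of noise. We stress that this part is needed in the proof: we do not treat the noise of \cite{ovy} alone, and we obtain no explicit speed at which $R$ may decrease with $N$.

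Our energy estimate resembles one in the work of Franco, Gon\c calves and Neumann \cite{fgn} on the exclusion process with a slow bond. There an entropy bound is converted into a variational inequality, in which a linear form minus a weighted square is bounded over all test functions. The constant does not depend on the strength of the slow bond, and this is what allows that parameter to be removed. Here the weak bonds join particles at distance less than $R$. We insert in the corresponding inequality a test field which pairs each fast particle with slow partners, and this controls the fourth moment of the velocities. The argument fails when a region of size $R$ is nearly empty or very hot, so we kill the process when such a region appears. Creating one costs an entropy of order $R^d$ per particle, while the noise produces an error of order $R^{4-o(1)}$. Hence killing is unlikely when $d\le3$.

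Let us mention the closest earlier results. The ergodic part of the problem was studied for the true kinetic energy in \cite{lo,flo}. In \cite{ny} the Euler equations are derived from quantum dynamics, with a Gaussian tail bound on the velocities as an assumption. For chains of oscillators, treated in \cite{bo}, the cubic current is absent. For hard spheres, \cite{dhm} reaches the Euler equations of the ideal gas through the Boltzmann equation, hence at vanishing density. Our test field is a particle version of the estimates on the entropy production of the Landau equation in \cite{dv,cdh}. Section \ref{s3} follows the strategy of \cite{ovy}, and the virial theorem proved there is known for Gibbs states in great generality, see \cite{u}.

Section \ref{s2} contains the definitions and the results. In Section \ref{s3} we characterize the stationary states of the infinite system. In Section \ref{s4} we introduce the killed process, prove the energy estimate and deduce local equilibrium. The main theorem is proved in Section \ref{s5}. Appendix \ref{sA} collects bounds on partition functions, and Appendix \ref{sB} comments on the noise.

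\textbf{Notations:} The constants $C,c>0$ depend only on the dimension, the potential, the kernels of the noise and the solution of \eqref{euler}. Constants $C_R$ may also depend on $R$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in time. We write $\Lambda_\ell=(-\ell/2,\ell/2)^d$ and $\Phi(s)=\min\{s^2,s\}$.

\section{Statement of results}\label{s2}

We first define the dynamics, then the thermodynamic functions and the solutions of \eqref{euler} under consideration. The results come last.

Let $d\in\{2,3\}$. The potential $V\in C^\infty(\bb R^d)$ is radial, nonincreasing in $|z|$, zero for $|z|\ge1$, and $V(0)>0$. A configuration $\omega=(q_i,v_i)_{i\le n}$ consists of any number $n$ of points of $\bb T^d\times\bb R^d$. The Liouville measure is $d\omega=\frac{N^{dn}}{n!}\prod_i dq_i\,dv_i$. With $z_{ij}=N(q_i-q_j)$, put
\begin{equation*}
e_i=\frac{|v_i|^2}2+\frac12\sum_{j\ne i}V(z_{ij})\,,\qquad \sigma_i=-\frac12\sum_{j\ne i}z_{ij}\otimes\nabla V(z_{ij})\,,\qquad \zeta_i=(1,v_i,e_i)\,,
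\end{equation*}
\begin{equation*}
m_i=\sum_{j\ne i}V(z_{ij})+2\tr\sigma_i\,,\qquad b_i=1+|v_i|^2+m_i\,,\qquad H=\sum_ie_i\,.
\end{equation*}
The number $m_i\ge0$ measures the crowding around particle $i$, and $|\sigma_i|\le Cm_i$.

Cut space into cells so small that $V(z_{ij})\ge V(0)/2$ for two particles in the same cell. If $k_a$ is the number of particles in the cell $a$, then
\begin{equation}\label{super}
k_a^2\le C\sum_{i\in a}(1+e_i)\,,\qquad \sum_{i\in a}m_i\le C\sum_{a'\text{ near }a}k_{a'}^2\,.
\end{equation}
The first bound uses only the interactions inside $a$.

For a pair $i\ne j$, let $w=v_i-v_j$ and $\p^l=\p_{v_i^l}-\p_{v_j^l}$. The vector fields
\begin{equation*}
X_{ij}^{kl}=w^k\p^l-w^l\p^k\,,\qquad k<l\,,
\end{equation*}
rotate $w$ and preserve $v_i+v_j$ and $|v_i|^2+|v_j|^2$. We write $X_{ij}$ for their collection and $S_{ij}=\sum_{k<l}(X^{kl}_{ij})^2$.

\begin{definition}
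Let $\gamma$ be an even, strictly positive Schwartz function, and $\gamma_N(q)=\sum_{k\in\bb Z^d}\gamma(N(q+k))$. Let $\phi$ be an even probability density, supported in the unit ball, with $\sqrt\phi$ smooth, and $\phi_R=R^{-d}\phi(\cdot/R)$. Let $\theta_N\to\infty$ with $\theta_N=o(N^{1/4})$. The particle system is the diffusion with generator $\mc A+\mc S^0+\mc S^1$, where
\begin{equation*}
\mc A=\sum_iv_i\cdot\nabla_{q_i}-N\sum_{i\ne j}\nabla V(z_{ij})\cdot\nabla_{v_i}\,,\qquad \mc S^r=\sum_{i<j}a^r_{ij}S_{ij}\,,
\end{equation*}
\begin{equation*}
a^0_{ij}=\theta_N\gamma_N(q_i-q_j)\,,\quad a^1_{ij}=\frac{\nu}{N^d}\,\phi_R(q_i-q_j)B_{ij}\,,\quad B_{ij}=1+|v_i-v_j|^2+m_i+m_j\,.
\end{equation*}
Its law is denoted by $\bb P_N$. We always assume $|\log R|^{-1/2}\le\nu\le1$.
\end{definition}

Let $\lambda=(\lambda^0,\beta u,-\beta)$, with $u\in\bb R^d$ and $\beta>0$. For a configuration in $\Lambda_\ell$, in microscopic units, let $\ell^dU^\ell$ be the vector formed by its number of particles, its momentum and its energy, counting only interactions inside $\Lambda_\ell$. Set
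\begin{equation*}
p(\lambda)=\lim_{\ell\to\infty}\ell^{-d}\log\int_{\Lambda_\ell}e^{\ell^d\lambda\cdot U^\ell}\,d\omega\,,\qquad P=p/\beta\,.
\end{equation*}
The limit exists and is convex, see Appendix \ref{sA}.

\begin{definition}
The one-phase region $\mc O$ is the set of $\lambda$ near which $p$ is smooth with positive definite Hessian. The map $\lambda\mapsto U=(\rho,\rho u,e)=\nabla p(\lambda)$ is a diffeomorphism of $\mc O$ onto an open set $\mc U$. A regular solution is a smooth solution $U:[0,T]\times\bb T^d\to\mc U$ of \eqref{euler}. We denote by $\lambda(t,x)$ its parameters.
\end{definition}

At each temperature, $\mc O$ contains all sufficiently small activities \cite[Chapter 4]{r}. Write \eqref{euler} as $\p_tU+\sum_k\p_kJ_k(U)=0$. Direct differentiation shows that $J_k=\nabla\Pi_k(\lambda)$, where $\Pi_k=p\,u^k$. Thus \eqref{euler} is the symmetric hyperbolic system
\begin{equation}\label{sym}
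p''\,\p_t\lambda+\sum_k\Pi_k''\,\p_k\lambda=0\,,
\end{equation}
and smooth data in $\mc U$ have a regular solution for some $T>0$, see \cite{m}.

\begin{definition}
Given a regular solution, let
\begin{equation*}
\psi_t=\exp\Big\{\sum_i\lambda(t,q_i)\cdot\zeta_i-N^d\int_{\bb T^d}p(\lambda(t,x))\,dx\Big\}\,.
\end{equation*}
The initial laws $f_0\,d\omega$ are in local equilibrium if $\int f_0\log(f_0/\psi_0)\,d\omega=o(N^d)$.
\end{definition}

By Lemma \ref{block}, the local Gibbs state $\psi_0/\int\psi_0\,d\omega$ is an example. From now on we fix a regular solution and initial laws in local equilibrium. The bound on large velocities reads as follows.

\begin{proposition}\label{moment}
There is a constant $K_0$, independent of $R$ and $\nu$, such that for all small $R$ and all $A>0$,
\begin{equation*}
\limsup_{N\to\infty}\bb P_N\Big[\int_0^T\frac1{N^d}\sum_i|v_i(t)|^4\,dt>A\Big]\le\frac{K_0}A+R^{1/2}\,.
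\end{equation*}
\end{proposition}

It is proved together with our main result.

\begin{theorem}\label{main}
For all small $R$ and every continuous $G:\bb T^d\to\bb R^{d+2}$ with $|G|\le1$,
\begin{equation*}
\limsup_{N\to\infty}\,\sup_{t\le T}\,\bb P_N\Big[\,\Big|\frac1{N^d}\sum_iG(q_i(t))\cdot\zeta_i(t)-\int_{\bb T^d}G(x)\cdot U(t,x)\,dx\Big|>R\Big]\le R^{1/2}\,.
\end{equation*}
\end{theorem}

A diagonal argument over a countable dense set of functions $G$ gives the following.

\begin{corollary}
There are $R_N\to0$ and $\nu_N\to0$ for which the empirical measures of mass, momentum and energy converge in probability to $U(t,x)\,dx$, for every $t\le T$.
\end{corollary}

\section{Characterization of stationary states}\label{s3}

In this section we use microscopic units. Let $\mc X$ be the space of configurations $(z_i,v_i)$ in $\bb R^d\times\bb R^d$ with finitely many particles over each bounded set of positions. Its topology is generated by the sums $\sum_i\varphi(z_i,v_i)$, with $\varphi$ bounded, continuous and zero for large $|z|$. Here $z_{ij}=z_i-z_j$, the force is $\mathsf F_i=-\sum_j\nabla V(z_{ij})$, and $\mc A_\infty=\sum_i(v_i\cdot\nabla_{z_i}+\mathsf F_i\cdot\nabla_{v_i})$.

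\begin{definition}
A bounded function $F$ on $\mc X$ is a test function if:
\begin{itemize}
\item it depends only on the particles in a bounded set, and it is smooth in their coordinates, with first and second partial derivatives bounded uniformly;
\item for some bounded set $B$ and some $k_0$, we have $F=0$ when $B$ contains more than $k_0$ particles, and $\nabla_{v_i}F=0$ unless $z_i\in B$ and $|v_i|\le k_0$.
\end{itemize}
\end{definition}

\begin{definition}
An observable is a linear combination of quantities $g_i=\chi(v_i)\xi_i$, where $\chi\in C_c(\bb R^d)$ and $\xi_i$ is one of $1$, $\frac12\sum_{j\ne i}V(z_{ij})$, $\sigma_i^{kl}$. For $U\in\mc U$ we set $\hat g(U)=\langle\chi\rangle\,\hat\xi$. Here $\langle\cdot\rangle$ is the average for the Maxwellian with mean $u$ and covariance $\beta^{-1}I$, and $\hat\xi$ is respectively
\begin{equation*}
\rho\,,\qquad e-\frac{\rho|u|^2}2-\frac{d\rho}{2\beta}\,,\qquad \Big(P-\frac\rho\beta\Big)\delta_{kl}\,.
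\end{equation*}
The block average of $g$ is $g^\ell=(\ell-2)^{-d}\sum_{z_i\in\Lambda_{\ell-2}}g_i$, for $\ell\ge4$.
\end{definition}

Notice that $\chi(v_i)m_i$ is an observable. By \eqref{super},
\begin{equation}\label{gl}
|g_i|\le Ab_i\quad\Longrightarrow\quad|g^\ell|\le CA\,(1+|U^\ell|)\,.
\end{equation}

\begin{proposition}\label{ergodic}
Let $Q$ be a translation invariant finite measure on $\mc X$ with $\int\sum_{z_i\in\Lambda_1}b_i\,dQ<\infty$. Assume that:
\begin{enumerate}
\item[(a)] given the positions, the law of the velocities is invariant under the flows of all the fields $X^{kl}_{ij}$;
\item[(b)] $\int\mc A_\infty F\,dQ=0$ for every test function $F$;
\item[(c)] the nonempty configurations in which all velocities coincide form a null set.
\end{enumerate}
Let $\bar U=\lim_\ell U^\ell$. Then $g^\ell\to\hat g(\bar U)$ in measure on $\{\bar U\in\mc U\}$, for every observable $g$.
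\end{proposition}

All spatial averages below converge in $L^1(Q)$ by the ergodic theorem, since pairs at bounded distance have finite intensity by \eqref{super}. We discard the empty configuration and normalize $Q$. The particle density $\rho$ is then positive almost surely. Particles are labelled through their positions, ties being broken at random.

\begin{lemma}\label{vel}
There are translation invariant random variables $u\in\bb R^d$ and $\beta\in(0,\infty)$ such that, given these and the positions, the velocities are independent with the Maxwellian law of parameters $(u,\beta)$.
\end{lemma}

\begin{proof}
By (a), the direction of $v_i-v_j$ is uniform given everything else. In particular the velocities are exchangeable. By de Finetti's theorem they are independent with law $\mu$, given the positions and their limiting empirical law $\mu$, which has a finite second moment.

Rotating one pair does not change $\mu$, so $\mu\otimes\mu$ is invariant under these rotations. Hence the Fourier transform is such that $\hat\mu(a+b)\hat\mu(a-b)$ depends only on $a$ and $|b|$. Expanding at $b=0$, the Hessian of $\log\hat\mu$ is a multiple of the identity near the origin. As $d\ge2$, it is constant there. Thus $\mu$ is a Maxwellian or a point mass, and (c) excludes the latter.
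\end{proof}

\begin{lemma}\label{pos}
Condition on $(\rho,u,\beta)$, on the positions outside $\Lambda_L$ and on the number $k$ of particles inside. Then the positions $y\in\Lambda_L^k$ inside have a density proportional to $\exp\{-\beta E(y)-\beta E^{\rm ext}(y)\}$, where $E$ is their potential energy and $E^{\rm ext}\ge0$ is their interaction with the outside.
\end{lemma}

\begin{proof}
We first show that (b) holds conditionally on $(\rho,u,\beta)$. Let $\iota\in C_c^\infty(\bb R^d)$ have integral one, and let $Y_s$ be a finite vector of averages $s^{-d}\sum_i\iota(z_i/s)\chi(v_i)$, with $\chi\in C_c^\infty$. Let $\Gamma$ be smooth with bounded derivatives and $F$ a test function. Then $F\,\Gamma(Y_s)$ becomes a test function after multiplication by $\vartheta(k^{-1}\sum_i\varphi(z_i))$, for suitable cutoffs $\vartheta$ and $\varphi$. The image of this factor under $\mc A_\infty$ is $O(1/k)$ in $L^1(Q)$. Letting $k\to\infty$, we get $\int\mc A_\infty(F\,\Gamma(Y_s))\,dQ=0$.

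As $s\to\infty$, the components of $Y_s$ tend to $\rho\langle\chi\rangle$. By Lemma \ref{vel}, those of $\mc A_\infty Y_s$ tend in $L^1$ to the product of $\langle\nabla\chi\rangle$ with the spatial average of the forces, which is zero because $\nabla V$ is odd. The numbers $\rho\langle\chi\rangle$ determine $(\rho,u,\beta)$, so the claim follows. We now regard $(\rho,u,\beta)$ as fixed.

Let $\varphi\in C_c^\infty(\Lambda_L^k;\bb R^{dk})$ be equivariant under permutations. Let $\Gamma$ be a smooth local function of the outside positions, with bounded derivatives, which vanishes when one of them is near $\p\Lambda_L$. Put $Y_i=\Gamma\varphi_i(y)$ if $\Lambda_L$ contains exactly $k$ particles and $i$ is one of them, and $Y_i=0$ otherwise. For $\chi\in C_c^\infty(\bb R^d;\bb R^d)$, the sum $F=\sum_i\chi(v_i)\cdot Y_i$ is a test function. By Gaussian integration by parts, the mean of $\mc A_\infty F$ over the velocities is
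\begin{equation*}
\sum_j u\cdot\nabla_{z_j}\sum_i\langle\chi\rangle\cdot Y_i+\sum_{i}\sum_{l,l'}\langle\p_l\chi^{l'}\rangle\big(\beta^{-1}\p_{z_i^l}Y_i^{l'}+\mathsf F_i^lY_i^{l'}\big)\,.
\end{equation*}
The first sum is a derivative along translations, so it has mean zero. Letting $\chi(v)\to v$, we find that $\Gamma\,\{\dv\varphi-\beta\varphi\cdot\nabla(E+E^{\rm ext})\}$, restricted to configurations with $k$ particles inside, has mean zero. Almost surely no particle lies on $\p\Lambda_L$, so these functions $\Gamma$ determine conditional expectations. Hence the conditional law of $y$, multiplied by $e^{\beta(E+E^{\rm ext})}$, has zero distributional gradient in $\Lambda_L^k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ergodic}]
We use the functions $Z$, $\Xi$, $p^c$ and $\alpha(\lambda)$ of Appendix \ref{sA}. Fix $\alpha'\in\bb R$, $\beta'>0$ and a symmetric matrix $A$. The normalization in Lemma \ref{pos} is at least $k!\,Z(\Lambda_{L-2},k,\beta)$. Since $E^{\rm ext}\ge0$, the change of variables $y\mapsto e^Ay$ shows that
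\begin{equation*}
\exp\big\{\beta E(y)-\beta'E(e^Ay)+k(\alpha'+\tr A)\big\}\,\frac{Z(\Lambda_{L-2},k,\beta)}{\Xi(e^A\Lambda_L,\alpha',\beta')}
\end{equation*}
has mean at most one.

Let $\mathsf e(A)$ be the spatial average of $\frac12\sum_{j\ne i}V(e^Az_{ij})$, and let $\alpha$ minimize $p^c(\alpha,\beta)-\alpha\rho$. By Markov's inequality and \eqref{thermo}, letting $L\to\infty$, almost surely
\begin{equation}\label{min}
e^{\tr A}p^c(\alpha',\beta')-\rho(\alpha'+\tr A)+\beta'\mathsf e(A)\;\ge\;p^c(\alpha,\beta)-\rho\alpha+\beta\mathsf e(0)\,.
\end{equation}
By continuity, this holds for all $(\alpha',\beta',A)$ at once.

Let $\lambda$ have velocity $u$, inverse temperature $\beta$ and $\alpha(\lambda)=\alpha$. The function $\alpha(\cdot)$ is convex, with gradient $(1,u,\frac{|u|^2}2+\frac d{2\beta})$ at $\lambda$. By Lemma \ref{vel}, $\bar U$ is $\rho$ times this vector, plus $(0,0,\mathsf e(0))$. So \eqref{min} with $A=0$ implies that $\bar U$ is a subgradient of $p$ at $\lambda$. If $\bar U=\nabla p(\lambda_*)$ with $\lambda_*\in\mc O$, strict convexity near $\lambda_*$ forces $\lambda=\lambda_*$. This identifies $u$, $\beta$ and $\mathsf e(0)$.

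Finally, take $(\alpha',\beta')=(\alpha,\beta)$ in \eqref{min} and differentiate at $A=0$. If $\bar\sigma$ is the spatial average of $\sigma_i$, we get $\beta\bar\sigma=(p-\rho)I$. Thus the average of each $\xi_i$ is $\hat\xi(\bar U)$, and Lemma \ref{vel} ends the proof.
\end{proof}

\section{Energy estimates and local equilibrium}\label{s4}

We return to the torus. Throughout, $R$ is small and
\begin{equation*}
M=|\log R|^{3/4}\,,\qquad\text{so that}\qquad \nu M\to\infty\,,\quad RM^{12}\to0\quad\text{as }R\to0\,.
\end{equation*}
We shall need the quantities
\begin{equation*}
\bar b=\frac1{N^d}\sum_ib_i\,,\quad \mc W=\frac1{N^d}\sum_ib_i(1+|v_i|^2)\,,\quad \mc T_k(s)=\frac1{N^d}\sum_ib_i|v_i|^k\one_{\{|v_i|>s\}}\,.
\end{equation*}

\subsection{The killed process}
Let
\begin{equation*}
\rho_R(x)=N^{-d}\sum_i\phi_R(x-q_i)\,,\qquad b_R(x)=N^{-d}\sum_i\phi_R(x-q_i)\,b_i\,,
\end{equation*}
\begin{equation*}
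\mc G=\{\min\rho_R>c_0,\ \max b_R<C_0\}\,,\qquad \mc G'=\{\min\rho_R\ge2c_0,\ \max b_R\le C_0/2\}\,.
\end{equation*}
The constants $c_0,C_0$ are those of Lemma \ref{good} and do not depend on $R$. On $\mc G$ we have $\bar b\le C_0$ and $\mc W\le CM^2+2\mc T_2(6M)$.

Choose a smooth function $\Theta$ with values in $[0,1]$, equal to zero on $\mc G'$ and to one outside $\mc G$. We kill the process at rate
\begin{equation*}
\kappa=K\,\Theta\,(1+\mc W)^2\,,
\end{equation*}
where $K\ge1$ will depend on $R$ only. Let $f_t$ be the density of the surviving process. The true density is at least $f_t$, and the probability of being killed before time $t$ is $\int_0^t\int\kappa f_s\,d\omega\,ds$. Set
\begin{equation*}
h_N(t)=N^{-d}\int f_t\log\frac{f_t}{\psi_t}\,d\omega\,,\qquad D^r(f)=\sum_{i<j}\int a^r_{ij}\frac{|X_{ij}f|^2}f\,d\omega\,.
\end{equation*}
By Lemma \ref{block}, $h_N\ge-o(1)$.

For fixed $N$, we may approximate $f_0$ in $L^1$ and in entropy by smooth positive densities bounded by a multiple of $\psi_0$. So we assume that $f_0$ is of this kind. The generator is $\mc A$ plus a sum of squares of smooth vector fields. All these fields are divergence free and tangent to the compact level sets of $(n,H)$. Therefore $f_t$ is smooth, positive and bounded by a multiple of $e^{Cn-cH}$. Computing on $\{n+H\le k\}$ and letting $k\to\infty$, we obtain
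\begin{equation}\label{entropy}
N^dh_N'=-D^0(f_t)-D^1(f_t)-\int f_t\,(\p_t+\mc A+\mc S^0+\mc S^1)\log\psi_t-\int\kappa f_t\Big(1+\log\frac{f_t}{\psi_t}\Big)\,.
\end{equation}

Let $a=cR^d$ be the constant of Lemma \ref{good}. The inequality $f\log(f/\psi)\ge sf-e^{s}\psi$, with $s=aN^d$, and that lemma give
\begin{equation}\label{kill}
-N^{-d}\int\kappa f_t\Big(1+\log\frac{f_t}{\psi_t}\Big)\le-a\int\kappa f_t+o(1)\,.
\end{equation}

\subsection{Energy estimates}
For $g=(g^{kl})_{k<l}$, write $X_{ij}\cdot g=\sum_{k<l}X_{ij}^{kl}g^{kl}$. We have $|X_{ij}\log f|^2\ge2g\cdot X_{ij}\log f-|g|^2$ and $X_{ij}a^1_{ij}=0$. Integrating by parts along the orbits of $X_{ij}$, we get the variational inequality
\begin{equation}\label{var}
\sup_{g}\;\sum_{i<j}\int a^1_{ij}\big\{-2X_{ij}\cdot g_{ij}-|g_{ij}|^2\big\}f\,d\omega\;\le\;D^1(f)\,.
\end{equation}
The supremum runs over fields $g_{ij}$ of polynomial growth which are smooth along these orbits. The next lemma provides the field that detects fast particles.

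\begin{lemma}\label{fast}
There are smooth fields $\tilde g_{ij}$, which vanish unless one of $|v_i|,|v_j|$ exceeds $3M$, such that $|X_{ij}\cdot\tilde g_{ij}|+|\tilde g_{ij}|^2\le C(|v_i|^2+|v_j|^2)$ and, on $\mc G$,
\begin{equation*}
N^{-d}\sum_{i<j}a^1_{ij}\big\{-2X_{ij}\cdot\tilde g_{ij}-|\tilde g_{ij}|^2\big\}\;\ge\;c\nu\,\mc T_2(6M)-C\nu\,\mc T_1(M)\,.
\end{equation*}
\end{lemma}

\begin{proof}
Let $L\ge1$ be a constant to be chosen, independent of $R$, so that $2L\le M$ for small $R$. Let $\eta$ be a smooth cutoff equal to $0$ for $|v|\le3M$ and to $1$ for $|v|\ge6M$, with $|v||\nabla\eta|\le C$. Let $y(v_*)$ be a smooth vector field equal to $v_*$ for $|v_*|\le L$ and to $0$ for $|v_*|\ge2L$, with $|y|\le2L$ and $|\nabla y|$ bounded by an absolute constant. Put $\eps=1/(8L^2)$. If $v=v_i$ is the larger velocity of the pair and $v_*=v_j$ the other, set
\begin{equation*}
\tilde g^{kl}=\eps\,\eta(v)\,\big(v^ky^l(v_*)-v^ly^k(v_*)\big)\,.
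\end{equation*}
This is smooth, since it vanishes when $|v|$ and $|v_*|$ are close.

By antisymmetry, $X_{ij}\cdot\tilde g=\sum_{k,l}w^k(\p_{v^l}-\p_{v_*^l})\tilde g^{kl}$. The derivatives in $v$ contribute at most $C|v|$ in absolute value. The derivatives in $v_*$ contribute
\begin{equation*}
-\eps\,\eta(v)\,\big\{(w\cdot v)\dv y-w\cdot(v\cdot\nabla)y\big\}\,.
\end{equation*}
For $|v_*|\le L$, the bracket equals $(d-1)\,w\cdot v\ge|v|^2/2$. In general it is bounded by an absolute constant times $|v|^2$. Also $|\tilde g|^2\le\frac12\eps\eta|v|^2$. Hence, on the set $|v|>3M$, $|v_*|\le2L$, outside of which $\tilde g$ vanishes,
\begin{equation*}
-2X_{ij}\cdot\tilde g-|\tilde g|^2\ge\eps\,\eta(v)|v|^2\Big(\tfrac12\one_{\{|v_*|\le L\}}-C_1\one_{\{|v_*|>L\}}\Big)-C|v|\,,
\end{equation*}
with $C_1$ absolute. On the same set, $b_i/4\le B_{ij}\le3b_i+m_j$.

Multiply by $N^{-d}\phi_R(q_i-q_j)B_{ij}$ and sum over $j$. On $\mc G$, the weights $N^{-d}\phi_R(q_i-q_j)$ have total mass between $c_0$ and $C_0$. They give mass at most $C_0/L^2$ to $\{|v_j|>L\}$, and they integrate $m_j$ to at most $C_0$. So the sum is at least
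\begin{equation*}
\eps\,\eta(v_i)|v_i|^2\,b_i\Big\{\frac18\Big(c_0-\frac{C_0}{L^2}\Big)-\frac{3C_1C_0}{L^2}\Big\}-Cb_i|v_i|\one_{\{|v_i|>3M\}}\,.
\end{equation*}
Choose $L$ so that the last bracket is at least $c_0/16$, and sum over $i$.
\end{proof}

To state the resulting inequality, fix continuous cutoffs $\chi_M,\chi'_M$ with
\begin{equation*}
\one_{\{|v|\le M\}}\le\chi_M\le\one_{\{|v|\le2M\}}\,,\qquad\one_{\{M\le|v|\le6M\}}\le\chi'_M\le\one_{\{M/2\le|v|\le7M\}}\,.
\end{equation*}
The microscopic currents are $j_i^k=v_i^k\zeta_i+\big(0,\sigma_i^{k\,\cdot},(\sigma_iv_i)^k\big)$. They satisfy $|j_i^k|\le Cb_i(1+|v_i|)$. Write $\lambda_i=\lambda(t,q_i)$, and define
\begin{align*}
\mc E&=\int\Big(\p_t\lambda\cdot U+\sum_k\p_k\lambda\cdot J_k(U)\Big)dx-\frac1{N^d}\sum_i\chi_M(v_i)\Big(\p_t\lambda_i\cdot\zeta_i+\sum_k\p_k\lambda_i\cdot j_i^k\Big)\,,\\
\Upsilon_{ij}&=(\lambda_i-\lambda_j)\cdot S_{ij}\zeta_i+\big|(\lambda_i-\lambda_j)\cdot X_{ij}\zeta_i\big|^2\,,\\
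\mc N&=\frac1{N^{2d}}\sum_{i<j}\phi_R(q_i-q_j)B_{ij}\Upsilon_{ij}\,\chi_M(v_i)\chi_M(v_j)\,,\qquad \mc T'=\frac1{N^d}\sum_ib_i\chi'_M(v_i)\,.
\end{align*}

\begin{proposition}[Energy estimate]\label{energy}
If $R$ is small and $K$ is large enough, depending on $R$, then
\begin{equation*}
h_N'+\frac{D^0(f_t)}{N^d}+\int\Big(c\nu\,\mc T_2(6M)+\frac a2\kappa\Big)f_t\;\le\;\int_{\mc G}\big(\mc E+\nu\mc N+CM\mc T'\big)f_t+o(1)\,.
\end{equation*}
\end{proposition}

\begin{proof}
We bound the terms of \eqref{entropy} in turn.

\emph{The Hamiltonian part.} We have
\begin{equation*}
\mc Av_i=-N\sum_j\nabla V(z_{ij})\,,\qquad \mc Ae_i=-\frac N2\sum_j\nabla V(z_{ij})\cdot(v_i+v_j)\,.
\end{equation*}
Symmetrizing in $i,j$ and expanding $\lambda_i-\lambda_j$, we get
\begin{equation*}
\mc A\log\psi_t=\sum_{i,k}\p_k\lambda_i\cdot j_i^k+O(N^{d-1}\mc W)\,.
\end{equation*}
Moreover $\int\sum_k\p_k\lambda\cdot J_k(U)\,dx=\int\sum_k\p_k\Pi_k(\lambda)\,dx=0$. Therefore
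\begin{equation}\label{t1}
-N^{-d}(\p_t+\mc A)\log\psi_t\le\mc E+C\mc T_1(M)+C\mc W/N\,.
\end{equation}

\emph{The first noise.} Since $X_{ij}(\zeta_i+\zeta_j)=0$,
\begin{equation*}
X_{ij}\log\psi_t=(\lambda_i-\lambda_j)\cdot X_{ij}\zeta_i\,,\qquad S_{ij}\log\psi_t=(\lambda_i-\lambda_j)\cdot S_{ij}\zeta_i\,.
\end{equation*}
Both $X_{ij}\zeta_i$ and $S_{ij}\zeta_i$ are polynomials of degree at most two in $(v_i,v_j)$. Let $n_i=\sum_j\gamma_N(q_i-q_j)|z_{ij}|$. By \eqref{super}, $\sum_in_i\le CN^d\bar b$ and $\max_in_i\le C(N^d\bar b)^{1/2}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{t2}
N^{-d}|\mc S^0\log\psi_t|\le\frac{C\theta_N}{N^{d+1}}\sum_in_i(1+|v_i|^2)\le C\theta_NN^{\frac d4-1}\,\bar b^{3/4}\mc W^{1/2}\,,
\end{equation}
and $\theta_NN^{d/4-1}\to0$.

\emph{The second noise.} Let $I_{ij}$ be the indicator of $|v_i|^2+|v_j|^2\le8M^2$, which is constant along the orbits of $X_{ij}$. We use \eqref{var} with
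\begin{equation*}
g_{ij}=I_{ij}\,X_{ij}\log\psi_t+\tilde g_{ij}\,.
\end{equation*}
The two summands have disjoint supports. Hence $-D^1(f_t)-\int f_t\,\mc S^1\log\psi_t$ is at most the integral, against $f_t$, of
\begin{equation}\label{far}
\sum_{i<j}a^1_{ij}\Big\{I_{ij}\Upsilon_{ij}-(1-I_{ij})S_{ij}\log\psi_t+2X_{ij}\cdot\tilde g_{ij}+|\tilde g_{ij}|^2\Big\}\,.
\end{equation}
Here $|\lambda_i-\lambda_j|\le CR$. Suppose that $|v_i|\ge|v_j|$. As $RM^2\le1$, the sum of the first two terms in the bracket differs from $\Upsilon_{ij}\chi_M(v_i)\chi_M(v_j)$ by at most $CR|v_i|^2\one_{\{|v_i|>M\}}$. Also $B_{ij}\le4b_i+b_j$. By Lemma \ref{fast}, on $\mc G$ the expression \eqref{far} divided by $N^d$ is at most
\begin{equation}\label{t3}
\nu\mc N+C\nu R\,\mc T_2(M)-c\nu\,\mc T_2(6M)+C\nu\,\mc T_1(M)\,.
\end{equation}

\emph{Conclusion.} We have
\begin{equation*}
\mc T_1(M)\le6M\mc T'+\frac{\mc T_2(6M)}{6M}\,,\qquad \mc T_2(M)\le36M^2\mc T'+\mc T_2(6M)\,.
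\end{equation*}
Recall that $\nu M$ is large and $RM$ is small. So, on $\mc G$ and for large $N$, the sum of \eqref{t1}, \eqref{t2} and \eqref{t3} is at most
\begin{equation*}
\mc E+\nu\mc N+CM\mc T'-\tfrac c2\nu\,\mc T_2(6M)+o(1)\,.
\end{equation*}
Outside $\mc G$, the quantities \eqref{t1} and \eqref{t2}, the expression \eqref{far} divided by $N^d$, and $\mc T_2(6M)$ are all bounded by $C_R(1+\mc W)^2$. For $K$ large, their sum is at most $a\kappa/2$, and it is absorbed by \eqref{kill}.
\end{proof}

On $\mc G$, the integrand on the right hand side of Proposition \ref{energy} is bounded by $C_R$. Outside $\mc G$ we have $(1+\mc W)^2\le\kappa$. Since $h_N(0)=o(1)$, it follows that
\begin{equation}\label{apriori}
\sup_{t\le T}h_N(t)+N^{-d}\int_0^TD^0(f_t)\,dt+\int_0^T\!\!\int(1+\bar b)\,\mc W f_t\,d\omega\,dt\le C_R\,.
\end{equation}

\subsection{Local equilibrium}
For $x\in\bb T^d$, let $\tau_x\omega\in\mc X$ be the periodic configuration with positions $N(q_i-x+k)$, $k\in\bb Z^d$. We write $U^\ell(x)$ and $g^\ell(x)$ for the block averages of $\tau_x\omega$.

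Let $Q_N$ be the image of $f_t\,d\omega\,dx\,dt$ under $(\omega,x,t)\mapsto\tau_x\omega$. It is translation invariant, and by \eqref{apriori} its energy density is bounded. Hence the sequence $Q_N$ is tight. It is enough to prove our results along subsequences on which it converges, so we assume from now on that $Q_N\to Q$.

Choose $\delta\in(0,1)$ such that the closed $\delta$-neighborhood $\mc K$ of the range of $U$ is contained in $\mc U$.

\begin{proposition}\label{oneblock}
For every observable $g$,
\begin{equation*}
\lim_{\ell\to\infty}\limsup_{N\to\infty}\int\big|g^\ell-\hat g(U^\ell)\big|\,\one_{\{U^\ell\in\mc K\}}\,dQ_N=0\,.
\end{equation*}
\end{proposition}

\begin{proof}
Replace the indicator by a larger continuous function of $U^\ell$ with compact support in $\mc U$. By \eqref{gl}, the integrand is bounded uniformly in $\ell$. It is continuous $Q$-almost everywhere. So it suffices to check that $Q$ satisfies the hypotheses of Proposition \ref{ergodic}. Its energy density is finite by Fatou's lemma.

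(a) Let $F_{ij}=\varphi(z_i,v_i,z_j,v_j)\,\Gamma$, where $\varphi\in C_c^\infty$ and $\Gamma$ is a bounded continuous local function of the other particles. Assume that $\Gamma$ vanishes when too many of them lie over the support of $\varphi$. The set of $x$ for which $F_{ij}(\tau_x\omega)\ne0$ has measure at most a constant times $N^{-d}\gamma_N(q_i-q_j)$. Integration by parts, the Cauchy--Schwarz inequality and \eqref{apriori} give
\begin{equation*}
\int\sum_{i\ne j}X^{kl}_{ij}F_{ij}\,dQ_N=O\big(\theta_N^{-1/2}\big)\,.
\end{equation*}
So the same integral vanishes for $Q$, which is (a).

(b) Let $F$ be a test function and $\bar F=\int F(\tau_x\omega)\,dx$. Since $\bar F$ is bounded and $\int_0^T\int\kappa f_t\le1$, the integral $\int_0^T\int f_t\,(\mc A+\mc S^0+\mc S^1)\bar F$ is bounded. At most $k_0$ particles, all of bounded speed, contribute velocity derivatives of $F$. Hence $|\mc S^0\bar F|=O(\theta_N\bar b)$ and $|\mc S^1\bar F|=O(\bar b\,\mc W)$. By \eqref{apriori},
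\begin{equation*}
\int\mc A_\infty F\,dQ_N=\frac1N\int_0^T\!\!\int f_t\,\mc A\bar F\;\longrightarrow\;0\,.
\end{equation*}
The function $\mc A_\infty F$ is continuous, and is bounded by a constant times the sum of $1+|v_i|$ over a bounded region. By \eqref{super}, this sum is bounded in $L^{4/3}(Q_N)$, so we may pass to the limit.

(c) Fix $\ell$. Let $E_s$ be the event that $\Lambda_\ell$ contains at least two particles and that all its velocities differ by less than $s$. Under a Gibbs measure in $\Lambda_\ell$, its probability is at most $Cs^d$. Apply Lemma \ref{block} to $A\one_{E_s}$, and use \eqref{apriori}. For $s$ small, depending on $A$, we get that $A\,Q(E_s)$ is bounded independently of $A$. Thus $Q(\bigcap_sE_s)=0$ for every $\ell$, which implies (c).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

The plan is to bound the three terms on the right hand side of Proposition \ref{energy} by the entropy, and then to apply Gronwall's inequality. Set
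\begin{equation*}
\mathsf d(x)=|U^\ell(x)-U(t,x)|\,,\qquad \mc D=\int_{\bb T^d}\Phi(\mathsf d(x))\,dx\,.
\end{equation*}
We denote by $\mathsf o$ any function of $(t,\omega)$ such that $\int_0^T\int|\mathsf o|f_t$ vanishes when $N\to\infty$ and then $\ell\to\infty$, with $R$ fixed.

Three remarks will be used repeatedly. First, for smooth $G$, the sum $N^{-d}\sum_iG(q_i)g_i$ equals $\int Gg^\ell\,dx+\mathsf o$. Second, where $\mathsf d\le\delta$ we may replace $g^\ell$ by $\hat g(U^\ell)$. By Proposition \ref{oneblock}, the error $\mathsf r(x)$ is bounded by $C_R$ and $\int|\mathsf r|\,dx=\mathsf o$. Third, by \eqref{gl},
\begin{equation}\label{faraway}
|g_i|\le Ab_i\ \text{ and }\ \mathsf d>\delta\quad\Longrightarrow\quad A+|g^\ell|\le CA\,\Phi(\mathsf d)\,.
\end{equation}

\begin{proposition}\label{p1}
We have $\;|\mc E|+M\mc T'\le CM\mc D+Ce^{-cM^2}+\mathsf o$.
\end{proposition}

\begin{proof}
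The observable $b_i\chi'_M(v_i)$ is bounded by $b_i$, and its equilibrium value on $\mc K$ is $O(e^{-cM^2})$. With \eqref{faraway}, this gives the bound on $\mc T'$.

The observables $\chi_M(v_i)\zeta_i$ and $\chi_M(v_i)j_i^k$ are bounded by $CMb_i$. So the set $\{\mathsf d>\delta\}$ contributes at most $CM\mc D$ to $\mc E$. Computing Gaussian moments, their equilibrium values at $U'\in\mc K$ are $U'$ and $J_k(U')$, up to $O(e^{-cM^2})$. It remains to bound
\begin{equation*}
\p_t\lambda\cdot(U'-U)+\sum_k\p_k\lambda\cdot\big(J_k(U')-J_k(U)\big)
\end{equation*}
for $|U'-U|\le\delta$. The differential of $J_k$ is $\Pi_k''(p'')^{-1}$. Hence the gradient of this expression at $U'=U$ is $\p_t\lambda+(p'')^{-1}\sum_k\Pi_k''\p_k\lambda$, which is zero by \eqref{sym}. The expression is therefore $O(|U'-U|^2)$.
\end{proof}

The next bound must be of order smaller than $R^d$, so we need two cancellations.

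\begin{proposition}\label{p2}
On $\mc G$, we have $\;|\mc N|\le C\mc D+CR^4M^{12}+Ce^{-cM^2}+\mathsf o$.
\end{proposition}

\begin{proof}
The product $B_{ij}\Upsilon_{ij}$ is symmetric in $i,j$, zero for $i=j$, polynomial of degree at most six in $(v_i,v_j)$, and affine in $(m_i,m_j)$. Expanding it, we obtain on $\mc G$
\begin{equation}\label{bil}
\mc N=\sum_s\iint\phi_R(x-y)\,c_s(x,y)\,g_s^\ell(x)\,(g'_s)^\ell(y)\,dx\,dy+\mathsf o\,,
\end{equation}
with a fixed finite number of terms. Each of the observables $g_s,g'_s$ is $\chi_M(v)$ times a monomial in $v$, possibly multiplied by $m$. Each $c_s$ is a constant times one component, or a product of two components, of $\lambda(x)-\lambda(y)$. Thus $|c_s|\le CR$ on the support of $\phi_R$. Since $\phi$ is even, also
\begin{equation}\label{parity}
\Big|\int\phi_R(x-y)\,c_s(x,y)\,\varphi(y)\,dy\Big|\le CR^2\|\varphi\|_{C^1}\,,
\end{equation}
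and likewise with $x$ and $y$ exchanged.

For each of these observables, write $g^\ell(x)=\hat g(U(t,x))+\Delta g(x)$. The functions $\hat g$ are bounded in $C^1(\mc K)$ uniformly in $M$. Together with \eqref{faraway}, this gives $|\Delta g|\le CM^6\mathsf d+|\mathsf r|$. We now expand \eqref{bil} in powers of $\Delta g$.

\emph{Order zero.} Let $\mc M$ be the product of the Maxwellian densities of $v_i$ and $v_j$ with parameters $\lambda(x)$ and $\lambda(y)$. Then $\Upsilon_{ij}=\mc M^{-1}S_{ij}\mc M$. The operator $S_{ij}$ is symmetric and annihilates functions of $|w|$. Therefore $\Upsilon_{ij}$ and $|w|^2\Upsilon_{ij}$ have mean zero under $\mc M$. So the term of order zero vanishes if the cutoffs $\chi_M$ are removed, and with them it is $O(e^{-cM^2})$.

\emph{Order one.} By \eqref{parity}, these terms are bounded by
\begin{equation*}
CR^2M^6\int\mathsf d\,dx+\mathsf o\le C\mc D+CR^4M^{12}+\mathsf o\,.
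\end{equation*}

\emph{Order two.} On $\mc G$ we have $\phi_R*\mathsf d\le C$, because $\phi_R*|U^\ell|$ is at most a constant times an average of $b_R$. So the terms containing $\mathsf r$ are $\mathsf o$. For the remaining one, write $\mathsf d=\mathsf d_1+\mathsf d_2$ with $\mathsf d_1=\mathsf d\,\one_{\{\mathsf d\le1\}}$. It is at most
\begin{equation*}
CRM^{12}\int\mathsf d\,(\phi_R*\mathsf d)\,dx\le CRM^{12}\int\big\{\mathsf d_1^2+2\,\mathsf d_2\,(\phi_R*\mathsf d)\big\}\,dx\le C\mc D\,.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let
\begin{equation*}
y_N(t)=h_N(t)+\int_0^t\!\!\int\Big(c\nu\,\mc T_2(6M)+\frac a2\kappa\Big)f_s\,d\omega\,ds\,.
\end{equation*}
Propositions \ref{energy}, \ref{p1} and \ref{p2} and Lemma \ref{quad} give
\begin{equation*}
y_N(t)\le CM\int_0^ty_N(s)\,ds+C\big(R^4M^{12}+e^{-cM^2}\big)+\eps_{N,\ell}\,,
\end{equation*}
where $\eps_{N,\ell}$ vanishes when $N\to\infty$ and then $\ell\to\infty$. Recall that $M=|\log R|^{3/4}$. By Gronwall's inequality, for small $R$,
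\begin{equation}\label{final}
\limsup_{N\to\infty}\,\sup_{t\le T}y_N(t)\le Ce^{CMT}\big(R^4M^{12}+e^{-cM^2}\big)\le R^{15/4}\,.
\end{equation}
Since $a=cR^d$ and $d\le3$, the probability of being killed before time $T$ is at most $CR^{3/4}+o(1)$.

Lemma \ref{quad} and \eqref{final} give $\int\mc Df_t\le CR^{15/4}+\eps_{N,\ell}$, uniformly in $t$. In particular $\int\bar bf_t\le C$, by \eqref{gl}. The quantities $N^{-d}\sum_iG(q_i)\cdot\zeta_i$ and $\int G\cdot U^\ell\,dx$ differ by at most $(C/\ell+o(1))\,\bar b$. Moreover $\int\mathsf d\,dx\le\mc D+\mc D^{1/2}$. Consequently,
\begin{equation*}
\limsup_{N\to\infty}\,\sup_{t\le T}\int\Big|N^{-d}\sum_iG(q_i)\cdot\zeta_i-\int G\cdot U(t,\cdot)\,dx\Big|\,f_t\,d\omega\le CR^{15/8}\,.
\end{equation*}
By Markov's inequality, the probability in the theorem is asymptotically at most $CR^{7/8}+CR^{3/4}$, which is less than $R^{1/2}$ for small $R$.
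\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
The observable $|v|^4\chi_{6M}(v)$ is bounded by $CM^2b_i$, and its equilibrium value on $\mc K$ is bounded by $C$. Hence
\begin{equation*}
N^{-d}\sum_i|v_i|^4\le C+CM^2\mc D+\mc T_2(6M)+\mathsf o\,.
\end{equation*}
By \eqref{final}, the integral of the right hand side against $f_t\,d\omega\,dt$ is asymptotically at most $C+C(M^2+\nu^{-1})R^{15/4}\le K_0$. Apply Markov's inequality on the event of survival up to time $T$.
\end{proof}

\appendix
\section{Thermodynamic tools}\label{sA}

Let $E$ denote the potential energy, and put
\begin{equation*}
Z(\Lambda,k,\beta)=\frac1{k!}\int_{\Lambda^k}e^{-\beta E(y)}\,dy\,,\qquad \Xi(\Lambda,\alpha,\beta)=\sum_{k\ge0}e^{\alpha k}Z(\Lambda,k,\beta)\,.
\end{equation*}
We use the existence of the thermodynamic limit in the following form \cite[Section 3.4]{r}. There is a finite convex function $p^c$ such that, if $\Lambda$ grows along dilates of any fixed parallelepiped and $k/|\Lambda|\to\rho\in(0,\infty)$, then
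\begin{equation}\label{thermo}
\frac{\log\Xi(\Lambda,\alpha,\beta)}{|\Lambda|}\to p^c(\alpha,\beta)\,,\qquad \frac{\log Z(\Lambda,k,\beta)}{|\Lambda|}\to\min_\alpha\{p^c(\alpha,\beta)-\alpha\rho\}\,.
\end{equation}
Integrating out the velocities, $p(\lambda)=p^c(\alpha(\lambda),\beta)$, where
\begin{equation*}
\alpha(\lambda)=\log\int e^{\lambda^0+\beta u\cdot v-\beta|v|^2/2}\,dv\,.
\end{equation*}
By convexity, the limit defining $p$ is locally uniform. Below we write $\lambda_\eps=\lambda+\eps(1,0,1)$.

\begin{lemma}\label{block}
Let $\lambda(\cdot)$ be a continuous profile with $\beta>0$, and $\psi=\exp\{\sum_i\lambda(q_i)\cdot\zeta_i-N^d\int p(\lambda)\,dx\}$. Then $\int\psi\,d\omega=e^{o(N^d)}$.

Moreover, fix $\ell$ and a small $\eps>0$. Let $F(x,\cdot)\ge0$ be functions of the configuration in $\Lambda_\ell$, and let
\begin{equation*}
\Delta=\sup_x\Big\{\ell^{-d}\log\int_{\Lambda_\ell}e^{\ell^d\{\lambda_\eps(x)\cdot U^\ell+F(x,\cdot)\}}\,d\omega-p(\lambda(x))\Big\}\,.
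\end{equation*}
Then, for every $f\ge0$ with $\int f\,d\omega\le1$,
\begin{equation*}
(1-o(1))\iint F(x,\tau_x\omega)\,f\,d\omega\,dx\le N^{-d}\int f\log\frac f\psi\,d\omega+\Delta_++o(1)\,.
\end{equation*}
The errors are uniform over compact families of profiles.
\end{lemma}

\begin{proof}
Place on the torus $\lfloor N/\ell\rfloor^d$ disjoint cubes of side $\ell/N$, with centers $x_b$. Since $|\zeta_i|\le C(1+e_i)$, for large $N$ and $q_i$ in the cube $b$,
\begin{equation*}
\lambda_{-\eps}(x_b)\cdot\zeta_i\le\lambda(q_i)\cdot\zeta_i\le\lambda_\eps(x_b)\cdot\zeta_i\,.
\end{equation*}
As $V\ge0$, the weight increases if we drop all interactions that are not internal to a cube. The integral then factorizes, and the region not covered contributes $e^{O(\ell N^{d-1})}$. Thus
\begin{equation}\label{fact}
\int\psi\,\exp\Big\{\ell^d\sum_bF(x_b,\tau_{x_b}\omega)\Big\}\,d\omega\le e^{N^d(\Delta+o(1))}\,.
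\end{equation}
Taking $F=0$, and then $\ell\to\infty$ and $\eps\to0$, we get the upper bound on $\int\psi\,d\omega$. For the lower bound, allow particles only in the concentric cubes of side $(\ell-2)/N$, which do not interact, and use $\lambda_{-\eps}$.

The last statement follows from \eqref{fact} and the entropy inequality
\begin{equation*}
\int Gf\le\int f\log(f/\psi)+\log_+\int e^G\psi+1\,,
\end{equation*}
after averaging over the translations of the family of cubes.
\end{proof}

\begin{lemma}\label{quad}
For $t\le T$ we have $\int\mc D\,f_t\,d\omega\le Ch_N(t)+\eps_{N,\ell}$, where $\eps_{N,\ell}$ does not depend on $t$ and vanishes when $N\to\infty$ and then $\ell\to\infty$.
\end{lemma}

\begin{proof}
There are $\delta_1,C_1>0$ such that $p(\lambda+\eta)\le p(\lambda)+\eta\cdot U+C_1|\eta|^2$ along the solution, for $|\eta|\le\delta_1$. Let $\Sigma$ be a finite subset of this ball containing $0$, and
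\begin{equation*}
F=\max_{\eta\in\Sigma}\big\{\eta\cdot(U^\ell-U(t,x))-C_1|\eta|^2\big\}\,.
\end{equation*}
If $\Sigma$ is fine enough, then $F\ge c\,\Phi(\mathsf d)-\eps$. Bounding the exponential of the maximum by a sum, we see that $\limsup_\ell\Delta\le C\eps$. Apply Lemma \ref{block} and let $\eps\to0$.
\end{proof}

\begin{lemma}\label{good}
There are $c_0,C_0,c>0$, independent of $R$, such that, with $a=cR^d$, we have $\int\kappa\,\psi_t\,d\omega\le e^{-2aN^d}$ for all large $N$ and all $t\le T$.
\end{lemma}

\begin{proof}
Let $\tilde\phi$ be a continuous cutoff equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge3$. Put
\begin{equation*}
\tilde b_R(x)=(RN)^{-d}\sum_i\tilde\phi\Big(\frac{x-q_i}R\Big)(1+e_i)\,.
\end{equation*}
Fix $x$ and a small constant $s>0$. We apply Chebyshev's exponential inequality and the first part of Lemma \ref{block} to the two profiles
\begin{equation*}
\lambda-s\,\phi\Big(\frac{x-\cdot}R\Big)(1,0,0)\qquad\text{and}\qquad\lambda+s\,\tilde\phi\Big(\frac{x-\cdot}R\Big)(1,0,1)\,.
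\end{equation*}
The first one decreases $\int p\,dx$ by at least $csR^d$, since $\rho$ is bounded below. The second one increases it by at most $CsR^d$. Hence, for $c_0$ small and $C'$ large, the events $\{\rho_R(x)\le3c_0\}$ and $\{\tilde b_R(x)\ge C'\}$ have $\psi_t$-measure at most $e^{-cR^dN^d}$.

If $\tilde b_R(x)<C'$, then, using \eqref{super}, we have $b_R\le CC'$ and $|\nabla\rho_R|\le CC'/R$ within distance $R/2$ of $x$. Take $C_0=2CC'$, and let $x$ run over a net whose mesh is a small multiple of $R$. We obtain that the complement of $\mc G'$ has $\psi_t$-measure at most $e^{-5aN^d}$, with $a=cR^d$ for a smaller $c$.

Finally, $\mc W\le N^d\bar b^2$, so $(1+\mc W)^4\le C_\eps N^{4d}e^{\eps(n+H)}$ for every $\eps>0$. By Lemma \ref{block}, $\int(1+\mc W)^4\psi_t\,d\omega\le e^{o(N^d)}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\section{Discussion on the noise}\label{sB}

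In a unit of macroscopic time a particle undergoes of the order of $N$ Hamiltonian collisions. The first noise acts on it at frequency $\theta_N\ll N$, and the second at frequency $\nu\le1$.

Each unbounded term of $B_{ij}$ has a role. The term $|v_i-v_j|^2$ lets Lemma \ref{fast} dominate the transport of kinetic energy. The terms $m_i+m_j$ let it dominate the transport of potential energy by fast dense clusters, which entropy does not control either. We take $V$ repulsive so that the equilibrium value of $m_i$ is a thermodynamic function.

The restriction $d\le3$ comes from comparing the error $R^{4-o(1)}$ with the cost $R^d$ of an empty or hot region. The order of the limits comes from Proposition \ref{oneblock}, which is proved by compactness and has no rate. Whether Theorem \ref{main} holds with $\nu=0$ remains open.

\begin{thebibliography}{99}

\bibitem{bo} N. Braxmeier-Even, S. Olla. \textit{Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise}. Arch. Ration. Mech. Anal., 213, 561--585 (2014).

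\bibitem{cdh} K. Carrapatoso, L. Desvillettes, L. He. \textit{Estimates for the large time behavior of the Landau equation in the Coulomb case}. Arch. Ration. Mech. Anal., 224, 381--420 (2017).

\bibitem{dhm} Y. Deng, Z. Hani, X. Ma. \textit{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}. arXiv:2503.01800.

\bibitem{dv} L. Desvillettes, C. Villani. \textit{On the spatially homogeneous Landau equation for hard potentials. II. $H$-theorem and applications}. Comm. Partial Differential Equations, 25, 261--298 (2000).

\bibitem{fgn} T. Franco, P. Gon\c calves, A. Neumann. \textit{Phase transition of a heat equation with Robin's boundary conditions and exclusion process}. Trans. Amer. Math. Soc., 367, 6131--6158 (2015).

\bibitem{flo} J. Fritz, C. Liverani, S. Olla. \textit{Reversibility in infinite Hamiltonian systems with conservative noise}. Comm. Math. Phys., 189, 481--496 (1997).

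\bibitem{kl} C. Kipnis, C. Landim. \textit{Scaling Limits of Interacting Particle Systems}. Springer (1999).

\bibitem{lo} C. Liverani, S. Olla. \textit{Ergodicity in infinite Hamiltonian systems with conservative noise}. Probab. Theory Related Fields, 106, 401--445 (1996).

\bibitem{m} A. Majda. \textit{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}. Springer (1984).

\bibitem{ny} B. Nachtergaele, H.-T. Yau. \textit{Derivation of the Euler equations from quantum dynamics}. Comm. Math. Phys., 243, 485--540 (2003).

\bibitem{ovy} S. Olla, S. R. S. Varadhan, H.-T. Yau. \textit{Hydrodynamical limit for a Hamiltonian system with weak noise}. Comm. Math. Phys., 155, 523--560 (1993).

\bibitem{po} A. Ya. Povzner. \textit{On the Boltzmann equation in the kinetic theory of gases}. Mat. Sb., 58, 65--86 (1962).

\bibitem{r} D. Ruelle. \textit{Statistical Mechanics: Rigorous Results}. Benjamin (1969).

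\bibitem{sp} H. Spohn. \textit{Large Scale Dynamics of Interacting Particles}. Springer (1991).

\bibitem{u} K. Uchiyama. \textit{Pressure in classical statistical mechanics and interacting Brownian particles in multi-dimensions}. Ann. Henri Poincar\'e, 1, 1159--1202 (2000).

\bibitem{y} H.-T. Yau. \textit{Relative entropy and hydrodynamics of Ginzburg--Landau models}. Lett. Math. Phys., 22, 63--80 (1991).

\end{thebibliography}

\end{document}
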